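# Every Algorithm for Gaussian Data Can Be Made Private at Additive Cost

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be any algorithm that takes $n$ samples and outputs $k$ bits. We construct a pure $\varepsilon$-differentially private algorithm that takes $n+\tilde O(k/\varepsilon^2)$ samples and reproduces the output distribution of $A$ on every Gaussian distribution. The mean and covariance are unknown and unbounded, and the bound does not depend on the dimension. The overhead is optimal up to logarithmic factors. This gives private posterior sampling and nearly Bayes-optimal estimation for every prior. We also characterize the approximately private sample complexity of Gaussian decision problems by a non-private quantity, a mutual information. The main tool is a new two-sided estimate for sampling exponentially small sets by random subspaces.

## 1. Introduction

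Chen, Ding, Majid and McKelvie [CDMM] ask how close a private algorithm can come to Bayes-optimal inference in high dimensions. They answer this for mean estimation and linear regression with *Gaussian priors*. They leave open general priors, posterior sampling, other inference tasks, and the effect of privacy on phase diagrams.

We address the statistical side of these questions for all models whose records are Gaussian vectors. These include location models, regression with Gaussian design and noise, spiked covariance models, and Gaussian graphical models.

**Conventions.** A dataset is a matrix $X\in\mathbb R^{N\times d}$ whose rows are records, and $X_B$ consists of the rows in $B$. An algorithm $M$ is $(\varepsilon,\delta)$-DP if
$$\Pr[M(X)\in E]\le e^\varepsilon\Pr[M(X')\in E]+\delta$$
for all events $E$ and *all* $X,X'$ differing in one row. It is $\varepsilon$-DP if $\delta=0$. Throughout, $0<\varepsilon\le1$ and $0<\beta,\delta\le\frac12$. "Gaussian" means $\mathcal N(\mu,\Sigma)$ with any $\mu$ and any $\Sigma\succeq0$. We write $A(P^n)$ for the output law of $A$ on $n$ independent samples from $P$. The letters $C,c$ denote positive absolute constants that may change from line to line.

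### 1.1 Best previously known results

* **Bayesian estimation.** [CDMM] obtain $(1+o(1))$ times the Bayes risk, in polynomial time, for the two Gaussian-prior models above. They use the robustness-to-privacy reduction [HKMN, AUZ], which needs a robust estimator for each problem.
* **Black-box methods.** Subsample-and-aggregate [NRS] multiplies the sample size by $\Omega(1/\varepsilon)$, even for one output bit. Linder, Raskhodnikova, Smith and Steinke [LRSS] obtain an additive overhead if $A$ is accurate on all subsets missing about $\log(1/\delta)/\varepsilon$ records; see also [BLMS]. An algorithm with constant success probability need not have this property, and boosting by repetition restores the factor $1/\varepsilon$.
* **Synthetic data.** Zare Moayedi, Yassaee and Ebrahimi [ZYE] generate $n$ Gaussian samples from $\tilde O(n+d\sqrt n/\varepsilon)$ records, under approximate DP and in polynomial time. To our knowledge this is the best previous way to simulate an arbitrary algorithm on Gaussian data. They prove that this approach must pay for the dimension.
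* **Characterizations.** Approximate DP is equivalent to replicability up to a quadratic loss in sample size [BGH+]. In distribution-free learning, bounded mutual information and privacy have been separated [BMNSY].

### 1.2 New results

**Theorem 1 (universal privatization).** *Let $A$ take $n$ samples in $\mathbb R^d$ and have at most $e^k$ possible outputs, where $k\ge1$. Put $\Lambda=\log\frac{2nk}{\varepsilon\beta}$ and $\kappa=C(k+\Lambda)\Lambda^2$. There is an $\varepsilon$-DP algorithm $M$ taking*
$$N\le n+\min\Big\{\frac{\kappa}{\varepsilon^2},\ \frac{\sqrt{n\kappa}+\kappa}{\varepsilon}\Big\}\tag{1}$$
*samples such that $\mathrm{TV}(M(P^N),A(P^n))\le\beta$ for every Gaussian $P$.*

Here are three immediate consequences under pure DP.

* Every $n$-sample test between two sets of Gaussians can be run with $n+\tilde O(1/\varepsilon^2)$ samples, with its error probabilities changed by at most $\beta$.
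* Every procedure that outputs an $s$-element support, as in sparse regression or sparse PCA, needs only $\tilde O(s\log d/\varepsilon^2)$ extra samples.
* A covariance $\Sigma\preceq I$ can be estimated to spectral error $\alpha\le\frac12$ with $\tilde O(d/\alpha^2+d^{3/2}/(\alpha\varepsilon)+d^2/\varepsilon)$ samples. To see this, round the empirical covariance to a net.

A *Bayesian Gaussian model* is any prior $\pi$ on a standard Borel space, together with a measurable family of Gaussians $P_\theta$.

**Theorem 2 (every prior).** *In a Bayesian Gaussian model, let $I=I(\theta;X_1,\dots,X_n)<\infty$. Let $\theta_1,\dots,\theta_L$ be independent draws from the posterior given $n$ samples. There is an $\varepsilon$-DP algorithm, with sample size (1) for $k=CL(I+1)/\beta$, whose outputs $\tilde\theta_1,\dots,\tilde\theta_L$ satisfy*
$$\mathrm{TV}\big((\theta,\tilde\theta_1,\dots,\tilde\theta_L),(\theta,\theta_1,\dots,\theta_L)\big)\le\beta .$$
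*Consequently, for every $\psi$ with values in the unit ball of a Hilbert space,*
$$\mathbb E\Big\|\frac1L\sum_l\psi(\tilde\theta_l)-\psi(\theta)\Big\|^2\le\Big(1+\frac1L\Big)\mathrm{mmse}_n(\psi)+4\beta,$$
*where $\mathrm{mmse}_n(\psi)$ is the non-private Bayes risk with $n$ samples.*

Suppose a sequence of models satisfies $(I+\log n)\log^2n=o(\varepsilon^2n)$. Letting $L\to\infty$ and $\beta\to0$ slowly, a private algorithm attains $\mathrm{mmse}_n+o(1)$ with $(1+o(1))n$ samples. In this regime, privacy does not move information-theoretic recovery thresholds, even in the leading constant.

Under approximate DP, only the information that $A$ reveals about the sample, for a *fixed* population, has a cost. Write $I_P(A)=I(X;A(X))$ for $X\sim P^n$.

**Theorem 3 (low information implies privacy).** *Let $A$ take $n$ samples and have countably many outputs. Let $R\ge1$ be an integer. There is an $(\varepsilon,\delta)$-DP algorithm $M$ taking*
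$$N\le n+\frac{CR}{\varepsilon^2}\log^5\frac{nR}{\varepsilon\delta\beta}$$
*samples such that $\mathrm{TV}(M(P^N),A(P^n))\le\beta+15\sqrt{I_P(A)/R}$ for every Gaussian $P$.*

Now fix a Bayesian Gaussian model, a finite action set $\mathcal Z$, and a loss with values in $[0,1]$. Let $N^*(r)$ be the least sample size of an $(\varepsilon,\delta)$-DP algorithm with Bayes risk at most $r$. Define
$$\Phi(r)=\inf\Big\{n+\frac{1+I(X;A(X)\mid\theta)}{\varepsilon^2}\ :\ A\text{ is any $n$-sample algorithm with Bayes risk}\le r\Big\}.$$

**Corollary 4 (characterization).** *If $\delta\log(|\mathcal Z|/\delta)\le\varepsilon^2$, then*
$$\Phi(r)\le CN^*(r)+\varepsilon^{-2}\qquad\text{and}\qquad N^*(r+\beta)\le\frac{C}{\beta^2}\,\Phi(r)\log^5\frac{\Phi(r)}{\delta\beta}.$$

Our algorithms are not computationally efficient. Section 7 shows that, under the low-degree heuristic, Theorem 1 cannot be made efficient. The same argument extends the computational lower bound of [CDMM] from failure probability $e^{-d}$ to constant failure probability, another question they leave open. Section 7 also proves that (1) is nearly optimal.

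### 1.3 The method

Rotate the $N$ records by a random orthogonal matrix fixing the all-ones vector, and run $A$ on the first $n$ rows. On Gaussian data this reproduces $A$ exactly. This classical resampling is also used in [AGHSV, ZYE].

We show that deleting a record changes the logarithm of each output probability by about $\sqrt{k/(N-n)}$, with an exponential tail and for any $A$. The tail is strong enough for a union bound over all sets of deleted records. A max–min over subsets then gives worst-case privacy. That last step is in the spirit of the extension and envelope constructions in [CD, LRSS, Fit].

## 2. Sampling small sets by random subspaces

Equip $\mathbb R^p$ with standard Gaussian measure. Let $\mathcal F_t$ be the class of even Borel functions $F:\mathbb R^p\to[0,e^t]$ with $\mathbb EF=1$. Let $G$ be a $p\times T$ matrix of independent standard Gaussians, and let $a$ be uniform on $S^{T-1}$. Define
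$$H=H(G)=\mathbb E_aF(Ga),\qquad \Psi_\Delta(h)=(e^{-\Delta}h-1)_++(1-e^\Delta h)_+ .$$
The function $\Psi_\Delta$ is convex and vanishes on $[e^{-\Delta},e^\Delta]$.

**Theorem 5.** *Let $T\ge3$, $k\ge\log T$ and $\eta=\sqrt{k/T}\le c/\log T$. If $1\le t\le\sqrt{kT}$ and $F\in\mathcal F_t$, then*
$$\mathbb E\,\Psi_{C\eta t}(H)\le Ce^{-k}.$$

The case $k\approx t\approx T^{1/3}$ is the regime of the Klartag–Regev sampling theorem [KR]. Pure DP requires $k$ and $t$ to be nearly as large as $T$. There the lower bound on $H$ is a quantitative statement of Frankl–Rödl type; compare [FR, GL].

We use four standard facts.

**(a) Gaussian Hölder inequality** [CDP, Theorem 1]. Let $\zeta_1,\dots,\zeta_q$ be jointly Gaussian, each standard in $\mathbb R^p$, with joint covariance at most $\lambda I$. Then $\mathbb E\prod_i|h(\zeta_i)|\le\|h\|_\lambda^q$. Note that $\|F\|_\lambda\le e^{t\min(1,\lambda-1)}$ for $F\in\mathcal F_t$ and $\lambda\ge1$.

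**(b) Gram matrices** [Ver, Theorem 5.58]. Let $\Gamma$ be the Gram matrix of $q$ independent uniform points of $S^{T-1}$, and let $\varrho=\min(1,\|\Gamma-I\|)$. Then $\Pr[\varrho>C\sqrt{q/T}+s]\le2e^{-cTs^2}$. By integration, for $b\ge0$,
$$\|\varrho\|_{2q}\le C\sqrt{q/T},\qquad \mathbb Ee^{b\varrho}\le C\exp\big(Cb\sqrt{q/T}+Cb^2/T\big).$$

**(c) Gaussian concentration.** If $g$ is $L$-Lipschitz, then $\log\mathbb Ee^g\le\mathbb Eg+L^2/2$ and $\Pr[g<\mathbb Eg-Ls]\le e^{-s^2/2}$.

**(d) Change of measure.** For probability measures with $d\nu/d\mu\le e^b$, we have $\int g\,d\nu\le b+\log\int e^g\,d\mu$.

**Lemma 6 (moments).** *For $t\ge1$, $F\in\mathcal F_t$ and even $q\ge2$,*
$$\|H-1\|_q\le Ct\sqrt{q/T}\,\exp\big(Ct\sqrt{q/T}+Cqt^2/T\big).$$

*Proof.* We have $\mathbb E(H-1)^q=\mathbb E\prod_{i\le q}(F(Ga_i)-1)$ with independent $a_i$. We claim that, for fixed $a_i$,
$$\Big|\mathbb E_G\prod_i(F(Ga_i)-1)\Big|\le(e\varrho t\,e^{\varrho t})^q.\tag2$$
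This is clear if $\varrho\in\{0,1\}$.

Otherwise write, in law, $Ga_i=\sqrt{1-\varrho}\,\xi_i+\sqrt\varrho\,\zeta_i$. Here the $\xi_i$ are independent standard Gaussians, and $\zeta$ is independent of them with covariance $(I+(\Gamma-I)/\varrho)\otimes I_p\preceq2I$. Put
$$h(y)=\mathbb EF(\sqrt{1-\varrho}\,\xi+\sqrt\varrho\,y)-1.$$
By (a), the left side of (2) is at most $\|h\|_2^q$.

Let $v_j$ be the squared norm of the degree-$j$ Hermite component of $F$, and let $V(r)=\sum_{j\ge2}v_jr^j$. Evenness gives $v_1=0$, so $\|h\|_2^2=V(\varrho)$. Applying (a) to two $r$-correlated Gaussians gives $1+V(r)\le e^{2rt}$. This proves (2) when $\varrho t\ge1$. When $\varrho t<1$, use
$$V(\varrho)\le(\varrho t)^2V(1/t)\le e^2(\varrho t)^2.$$

Finally, average (2) over the $a_i$ using Cauchy–Schwarz and (b). ∎

Moments do not bound $H$ from below when $\eta t$ is large. For that we repeatedly halve $t$ while losing little mass. Fix $\sigma^2=1/20$ and $\rho^2=19/20$, and put
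$$F_G(x)=\mathbb E_aF(\rho Ga+\sigma x).$$

**Lemma 7 (flattening).** *There are absolute constants $c_1,t_0>0$ with the following property. Let $k\ge1$, $\eta=\sqrt{k/T}\le c_1$, $t_0\le t\le2\sqrt{kT}$ and $F\in\mathcal F_t$. With probability at least $1-2e^{-2k}$, there is $\tilde F\in\mathcal F_{t/2}$ such that $F_G\ge\frac14e^{-C\eta t}\tilde F$ pointwise.*

*Proof.* Put $Z=\mathbb E_xF_G(x)$ and $Y=\mathbb E_xF_G(x)^2$.

*Lower bound on $Z$.* Let $h(y)=\mathbb E_x[F(\rho y+\sigma x)+e^{-t}]$. The integrand lies in $[e^{-t},e^{2t}]$, and $Z+e^{-t}=\mathbb E_ah(Ga)$.

Differentiating the Gaussian kernel shows that $\nabla\log h(y)$ is $\rho/\sigma$ times the mean of a probability measure whose density with respect to Gaussian measure is at most $e^{3t}$. By (d), $\|\nabla\log h\|\le C\sqrt t$.

The derivative of $g(G)=\log(Z+e^{-t})$ in a direction $B$ is
$$\int\langle\nabla\log h(Ga),Ba\rangle\,d\nu(a),\qquad d\nu(a)\propto h(Ga)\,da .$$
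The density of $\nu$ is at most $e^{3t}$. For unit $v$ and uniform $a$, we have $\mathbb Ee^{T\langle a,v\rangle^2/4}\le\sqrt2$. Hence (d) gives $\int\langle a,v\rangle^2d\nu\le Ct/T$. Summing over the rows of $B$,
$$\int\|Ba\|^2d\nu\le Ct\|B\|_F^2/T.$$
Thus $g$ is $Ct/\sqrt T$-Lipschitz.

Since $\mathbb Ee^g\ge1$, fact (c) shows that, with probability at least $1-e^{-2k}$,
$$g\ge-Ct^2/T-C\eta t\ge-C'\eta t.$$
For small $c_1$ and large $t_0$, this implies $Z\ge\frac12e^{-C'\eta t}$.

*Upper bound on $Y$.* For an integer $q\ge1$,
$$\mathbb EY^q=\mathbb E\prod_{i\le q}F(\rho Ga_{2i-1}+\sigma x_i)\,F(\rho Ga_{2i}+\sigma x_i).$$
Given the $a_i$, the $2q$ arguments are standard Gaussians with joint covariance at most $(1+\sigma^2+\|\Gamma-I\|)I$. By (a), $\mathbb EY^q\le\mathbb Ee^{2qt(\sigma^2+\varrho)}$. By (b),
$$\|Y\|_q\le C\exp\big(t/10+Ct\sqrt{q/T}+Cqt^2/T\big).$$
Take $q=\lceil20k/t\rceil$, so that $\sqrt{q/T}+qt/T\le C\eta$. By Markov's inequality, with probability at least $1-e^{-2k}$,
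$$Y\le e^{t/10}\|Y\|_q\le e^{t/4}.$$

*Truncation.* Let $b=2Y/Z$. Then $\mathbb E_x(F_G-b)_+\le Y/b=Z/2$, so $Z'=\mathbb E_x\min(F_G,b)\ge Z/2$. The function $\tilde F=\min(F_G,b)/Z'$ is even and has mean one. It satisfies $F_G\ge Z'\tilde F$ and
$$\tilde F\le4Y/Z^2\le16e^{t/4+2C'\eta t}\le e^{t/2}.\qquad∎$$

**Proof of Theorem 5.** Put $w=\eta t\le k$ and $\Delta=Cw$, with $C$ large.

*Upper tail.* For even $q$,
$$\mathbb E(e^{-\Delta}H-1)_+\le\Big(\frac{\|H-1\|_q}{e^\Delta-1}\Big)^q.$$
If $w\le1$, take an even $q\in[2k,4k]$. Lemma 6 gives $\|H-1\|_q\le C_1w$. If $w>1$, take an even $q\in[k/w,3k/w]$. Lemma 6 gives $\|H-1\|_q\le e^{C_1w}$. In both cases the right side is at most $e^{-k}$.

The first case and Markov's inequality also give an absolute constant $w_0>0$ such that, for all $T$ and all $k,t\ge1$,
$$w\le w_0\quad\Longrightarrow\quad\Pr[H<e^{-Cw}]\le e^{-2k}.\tag3$$

*Lower tail.* For integers $0\le i\le\log_2t$, take disjoint blocks $G_i$ of $T_i=\lfloor T/(2(i+1)^2)\rfloor$ columns of $G$. Put
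$$t_i=2^{-i}t,\qquad\eta_i=\sqrt{k/T_i}\le2(i+1)\eta,\qquad w_i=\eta_it_i .$$
Then $\sum_iw_i\le8w$ and $t_i\le2\sqrt{kT_i}$. Since $\eta\le c/\log T$, we may assume that every $\eta_i$ is below any prescribed absolute constant.

Let $j$ be the first index with $w_j\le w_0$. It exists because the last $t_i$ is less than $2$. For $i<j$ we have $t_i>w_0/\eta_i\ge t_0$.

Starting from $F_0=F$, apply Lemma 7 with $G_0,\dots,G_{j-1}$ in turn. This gives $F_{i+1}\in\mathcal F_{t_{i+1}}$ with
$$\mathbb E_{a_i}F_i(\rho G_ia_i+\sigma x)\ge e^{-Cw_i}F_{i+1}(x)\quad\text{for all }x.$$
The factor $\frac14$ has been absorbed using $w_i>w_0$. Then apply (3) to $F_j$ and $G_j$. Outside an event of probability $(2j+1)e^{-2k}\le Ce^{-k}$, we obtain
$$H'(G):=\mathbb E_{a_0,\dots,a_j}F\Big(\sum_{i<j}\rho\sigma^iG_ia_i+\sigma^jG_ja_j\Big)\ge e^{-\Delta}.$$

The argument of $F$ is $Ga'$, where $a'=(\rho a_0,\rho\sigma a_1,\dots,\sigma^ja_j,0)$ is a unit vector. Hence $H(G)=\mathbb E_OH'(GO)$ for a Haar orthogonal matrix $O$. Since $GO$ has the law of $G$, Jensen's inequality gives
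$$\mathbb E(1-e^\Delta H)_+\le\mathbb E(1-e^\Delta H')_+\le Ce^{-k}.\qquad∎$$

## 3. Deleting one record

Let $\mathcal U_m$ be the group of orthogonal $m\times m$ matrices fixing the all-ones vector $\mathbf 1$.

**Lemma 8.** *Let $m\ge n+T$ and $0<\varphi\le\frac12$. Let $K\ge\log(2m/\varphi)$ and suppose $\eta=\sqrt{K/T}\le c/\log m$. Let $U$ be Haar on $\mathcal U_m$, with last row $u$. If $f(U)\in[\varphi,2]$ depends only on the first $n$ rows, then*
$$\mathbb E\exp\Big(\frac c\eta\Big|\log\frac{\mathbb E[f\mid u]}{\mathbb Ef}\Big|\Big)\le3 .$$

*Proof.* The hypotheses force $T$ to be large. It suffices to prove that, for all $t\ge1$,
$$\Pr\Big[\Big|\log\frac{\mathbb E[f\mid u]}{\mathbb Ef}\Big|>C\eta t\Big]\le2e^{-t},\tag4$$
and then integrate. The absolute value of the logarithm is at most $K$. So (4) is trivial for $t>\sqrt{KT}/4$, and we assume $t\le\sqrt{KT}/4$.

For a subspace $V$, let $P_V$ be the orthogonal projection onto it, and put
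$$S_V=\{v\in V:\|v\|=1,\ \langle v,\mathbf 1\rangle=1\}.$$
The row $u$ is uniform on $S_{\mathbb R^m}$. Let $W$ be the orthogonal complement of the first $n$ rows. It has dimension $\tau=m-n$, and $\|P_W\mathbf 1\|^2=\tau$. Given the first $n$ rows, $u$ is uniform on $S_W$.

Fix a Borel set $E\subseteq S_{\mathbb R^m}$ of measure at least $e^{-t}$. Let $F=1_E/\Pr[u\in E]$, and let $Q$ be the average of $F$ over $S_W$. Then
$$\mathbb E[f\mid u\in E]=\mathbb E[fQ].\tag5$$
We show that $Q$ is concentrated by reducing to Theorem 5.

*Step 1: pass from points to planes.* If a two-dimensional subspace $\Pi$ has $\|P_\Pi\mathbf 1\|>1$, then $S_\Pi$ has two points. Let $\bar F(\Pi)$ be the average of $F$ over them. Otherwise put $\bar F(\Pi)=0$.

Suppose $\dim V=\|P_V\mathbf 1\|^2=D$, and let $\Pi$ be a uniform plane in $V$. Then $\|P_\Pi\mathbf 1\|^2/D$ has law $\mathrm{Beta}(1,\frac{D-2}2)$. Therefore
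$$p_D:=\Pr[\|P_\Pi\mathbf 1\|>1]=(1-1/D)^{(D-2)/2}=e^{-1/2+O(1/D)}.$$
The orthogonal maps of $V$ fixing $P_V\mathbf 1$ act transitively on $S_V$. Hence $\mathbb E\bar F(\Pi)$ equals $p_D$ times the average of $F$ over $S_V$.

Taking $V=\mathbb R^m$ shows that the function $(x,y)\mapsto\bar F(\mathrm{span}(x,y))/p_m$ on $\mathbb R^{2m}$ belongs to $\mathcal F_{2t}$. (Set it to zero when $x,y$ are dependent.) Apply Theorem 5 to this function, with $T_0=\lfloor T/4\rfloor$ columns and $k=2K$.

Regard $G$ as two $m\times T_0$ matrices. Their columns span a uniform subspace $V$ of dimension $s=2T_0\le\tau/2$. By rotation invariance,
$$\mathbb E[H(G)\mid V]=Q'(V):=\mathbb E_{\Pi\subseteq V}\bar F(\Pi)/p_m .$$
Jensen's inequality gives, with $\Delta=C\eta t$,
$$\mathbb E\Psi_\Delta(Q'(V))\le Ce^{-2K}.\tag6$$

*Step 2: compare with a uniform subspace.* Let $W'$ be a uniform $s$-dimensional subspace of $W$. We claim that the law of $W'$ has density at most $C$ with respect to that of $V$.

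Both laws are invariant under $\mathcal U_m$. This group acts transitively on the $s$-dimensional subspaces with a given value of $r=\|P_V\mathbf 1\|^2$. So it suffices to compare the two laws of $r$.

These are $D\cdot\mathrm{Beta}(\frac s2,\frac{D-s}2)$ with $D=\tau$ and $D=m$. Their densities are proportional to $r^{s/2-1}(1-r/D)^{(D-s-2)/2}$. On $(0,\tau)$, their log ratio $h$ satisfies
$$h'(r)=\frac{s+2-r}2\Big(\frac1{\tau-r}-\frac1{m-r}\Big).$$
Thus $h$ is maximal at $s+2$. Since $s\le\tau/2$, we have $h\ge\max h-C$ on the interval $|r-s|\le2\sqrt s$.

Under the uniform law, $r$ has mean $s$ and variance at most $2s$, so this interval has probability at least $\frac12$. As $e^h$ integrates to one, $\max h\le C$. This proves the claim.

*Step 3: conclude.* Put $\omega=p_\tau/p_m=e^{O(1/T)}$. Step 1 gives $\mathbb E[Q'(W')\mid W]=\omega Q$. By Jensen's inequality, Step 2 and (6),
$$\mathbb E\Psi_\Delta(\omega Q)\le Ce^{-2K}.$$
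Since $f\le2$ and $e^{-2K}\le\varphi/T\le\mathbb Ef/T$, it follows that
$$e^{-\Delta}(1-C/T)\,\mathbb Ef\le\mathbb E[f\,\omega Q]\le e^\Delta(1+C/T)\,\mathbb Ef .$$

Together with (5), this shows that $|\log(\mathbb E[f\mid u\in E]/\mathbb Ef)|\le C\eta t$ for every $E$ of measure at least $e^{-t}$. Hence the sets
$$\{\mathbb E[f\mid u]>e^{C\eta t}\mathbb Ef\}\quad\text{and}\quad\{\mathbb E[f\mid u]<e^{-C\eta t}\mathbb Ef\}$$
each have measure less than $e^{-t}$. This is (4). ∎

## 4. Proof of Theorem 1

For a Borel function $a:\mathbb R^{n\times d}\to[0,1]$ and a dataset $X$ with $m\ge n$ rows, define
$$\bar a(X)=\mathbb E_{U\in\mathcal U_m}\,a\big((UX)_{[n]}\big).$$
Put $\bar a(X)=0$ if $X$ has fewer than $n$ rows. The function $\bar a$ is invariant under $\mathcal U_m$.

If $X\sim P^m$ with $P$ Gaussian, then $X=\mathbf 1\mu^\top+\Xi\Sigma^{1/2}$ for a standard Gaussian matrix $\Xi$. Consequently,
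$$UX\sim P^m\quad\text{for every }U\in\mathcal U_m.\tag7$$

Given $\varphi,\lambda>0$, put $s(X)=\log(\bar a(X)+\varphi)$. For a dataset with $N$ rows, define
$$L_S(X)=\min_{B\subseteq S}\big\{s(X_B)+\lambda|S\setminus B|\big\},\qquad \ell(X)=\max_{S\subseteq[N]}\big\{L_S(X)-\lambda(N-|S|)\big\}.\tag8$$

**Proposition 9.** *Let $\varphi\le\frac12$, $\lambda\le1$, $N=n+2T$ and $K=\log(2N/\varphi)$. Suppose $T\ge CK\lambda^{-2}\log^2(N/\beta)$. Then:*

1. *$|\ell(X)-\ell(X')|\le2\lambda$ for all neighbouring $X,X'$.*
2. *For every fixed $X_0$ and Haar $U\in\mathcal U_N$, we have $\mathbb E\,e^{|\ell(UX_0)-s(X_0)|}\le1+\beta$.*

*Proof.* (1) Let $X,X'$ differ in row $i$, and let $S$ attain $\ell(X)$. If $i\notin S$, then $\ell(X')\ge\ell(X)$. If $i\in S$, then
$$L_S(X)\le L_{S\setminus i}(X)+\lambda=L_{S\setminus i}(X')+\lambda,$$
so $\ell(X')\ge\ell(X)-2\lambda$. Now exchange $X$ and $X'$.

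(2) Let $X=UX_0$, so that $s(X)=s(X_0)$. In (8), taking $B=S$ bounds $\ell$ from above, and taking $S=[N]$ bounds it from below. Hence
$$|\ell(X)-s(X)|\le\max_BD_B,\qquad D_B=|s(X_B)-s(X)|-\lambda(N-|B|).$$
The range of $s$ has length at most $K\le\lambda T$. So $D_B\le0$ unless $j=N-|B|$ lies in $[1,T]$.

Fix such a $B$. Define $Y_N=X_0$ and $Y_{m-1}=(U_mY_m)_{[m-1]}$, with independent Haar $U_m\in\mathcal U_m$. Permutation matrices belong to $\mathcal U_N$, so Haar invariance shows that $Y_{N-j}$ has the law of $X_B$.

Condition on $Y_m$, where $N-j<m\le N$, and put $f(U_m)=a((U_mY_m)_{[n]})+\varphi$. Given its last row $u$, the matrix $U_m$ is uniform on a coset of $\mathcal U_{m-1}$ acting on the other rows. Therefore
$$\mathbb Ef=e^{s(Y_m)},\qquad\mathbb E[f\mid u]=e^{s(Y_{m-1})}.$$
Lemma 8 applies. With $b=c\sqrt{T/K}$, it gives
$$\mathbb E\big[e^{b|s(Y_{m-1})-s(Y_m)|}\mid Y_m\big]\le3.$$
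Iterating over the $j$ steps yields $\mathbb Ee^{bD_B}\le(3e^{-b\lambda})^j$.

The hypothesis on $T$ ensures that $b\lambda\ge\log(6N/\beta)$, and in particular $b\ge1$. Using $(e^x-1)_+\le e^{bx}$,
$$\mathbb Ee^{\max_BD_B}-1\le\sum_{j\ge1}N^j(3e^{-b\lambda})^j\le\sum_{j\ge1}(\beta/2)^j\le\beta.\qquad∎$$

**Proof of Theorem 1.** Let $\mathcal Z$ be the output set and let $a_z(Y)=\Pr[A(Y)=z]$. Take
$$\lambda=\varepsilon/4,\qquad\varphi=\frac{\beta}{3|\mathcal Z|},\qquad T=\lceil C'(k+\Lambda)\Lambda^2/\varepsilon^2\rceil,\qquad N=n+2T.$$
Then $\log(N/\beta)=O(\Lambda+\log C')$. So for large $C'$, Proposition 9 applies with error $\beta/3$. Let $s_z,\ell_z$ be the resulting functions. Define $M$ by
$$\Pr[M(X)=z]\ \propto\ e^{\ell_z(X)}.$$

*Privacy.* Changing one row changes each weight, and hence the sum of the weights, by a factor of at most $e^{2\lambda}$. So $M$ is $\varepsilon$-DP.

*Accuracy.* Let $X\sim P^N$ and $p_X=(\bar a_z(X))_z$. By (7), $\mathbb Ep_X=A(P^n)$, and $X$ has the law of $UX$ for an independent Haar $U$. For a positive vector $v$ and a probability vector $p$, we have $\mathrm{TV}(v/\|v\|_1,p)\le\|v-p\|_1$. Proposition 9 therefore gives
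$$\mathbb E\,\mathrm{TV}(M(X),p_X)\le|\mathcal Z|\varphi+\sum_z\mathbb E\Big[e^{s_z(X)}\big(e^{|\ell_z(X)-s_z(X)|}-1\big)\Big]\le\frac\beta3+\Big(1+\frac\beta3\Big)\frac\beta3\le\beta .$$

*The second bound in (1).* We have shown that $n+\kappa_0/\varepsilon'^2$ samples suffice for $\varepsilon'$-DP whenever $\varepsilon'\in[\varepsilon,1]$, where $\kappa_0=C(k+\Lambda)\Lambda^2$. If $\kappa_0\le\varepsilon^2n$, then $\kappa_0/\varepsilon^2\le\sqrt{n\kappa_0}/\varepsilon$ and we are done.

Otherwise take $\varepsilon'=\min(1,\sqrt{\kappa_0/n})$. This needs $N'\le2\max(n,\kappa_0)$ samples. Run that algorithm on a random $N'$-subset of $N=\lceil2\varepsilon'N'/\varepsilon\rceil$ records. By amplification by subsampling [BBG], the privacy parameter is at most
$$\log\big(1+(N'/N)(e^{\varepsilon'}-1)\big)\le\varepsilon.$$
Also $N\le5(\sqrt{n\kappa_0}+\kappa_0)/\varepsilon$. Take $\kappa=25\kappa_0$. ∎

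## 5. Proof of Theorem 2

We compress the posterior samples by rejection sampling and apply Theorem 1.

Let $r_x$ be the density of the posterior given $x$ with respect to $\pi$. Each pair $(\theta_l,X)$ has the law of $(\theta,X)$. Since $r\log(1/r)\le1$, we have $\mathbb E(\log r_X(\theta_l))_+\le I+1$. Put
$$k_0=8L(I+1)/\beta,\qquad \omega(x)=\Pr\Big[\prod_lr_x(\theta_l)>e^{k_0}\ \Big|\ X=x\Big].$$
Markov's inequality gives $\mathbb E\,\omega(X)\le\beta/8$.

Independently of the data, draw a list of $J=\lceil2e^{k_0}\log(4/\beta)\rceil$ tuples from $\pi^{\otimes L}$. On input $x$, let $A$ scan the list and accept $(\vartheta_1,\dots,\vartheta_L)$ with probability $\min\{1,e^{-k_0}\prod_lr_x(\vartheta_l)\}$. It returns the first accepted tuple, or the first tuple of the list if none is accepted.

Averaged over the list, an accepted tuple has density proportional to $\min\{\prod_lr_x(\vartheta_l),e^{k_0}\}$. Its law is within $\omega(x)$ of the product posterior. If $\omega(x)\le\frac12$, the probability that no tuple is accepted is at most $\beta/4$. So for every $x$, the total variation error is at most $2\omega(x)+\beta/4$. The error in the joint law with $\theta$ is therefore at most $\beta/2$.

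For each fixed list, $A$ has at most $J\le e^{Ck_0}$ outputs. Apply Theorem 1 with error $\beta/2$. Its guarantee holds for every $\theta$, and a data-independent mixture of $\varepsilon$-DP algorithms is $\varepsilon$-DP. This proves the first claim.

Given $X$, the variables $\theta,\theta_1,\dots,\theta_L$ are independent and identically distributed. The average of the $\psi(\theta_l)$ therefore has risk exactly $(1+1/L)\,\mathrm{mmse}_n(\psi)$. The loss is at most $4$, which gives the second claim. ∎

## 6. Proofs of Theorem 3 and Corollary 4

We combine Proposition 9 with correlated sampling, as used in [GKM, BGH+], and with propose-test-release [DL].

Let $(E_z)$ be independent standard exponential variables. For a probability vector $p$, let $\chi(p)=\arg\min_zE_z/p(z)$. Use a fixed default $z_0$ if there is no unique minimizer. Then $\chi(p)$ has law $p$. For $p(z),p'(z)>0$,
$$\Pr[\chi(p)=\chi(p')=z]=\Big(\sum_y\max\Big\{\frac{p(y)}{p(z)},\frac{p'(y)}{p'(z)}\Big\}\Big)^{-1}\ge\frac{\min(p(z),p'(z))}{1+\mathrm{TV}(p,p')}.$$
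Summing over $z$ gives
$$\Pr[\chi(p)\ne\chi(p')]\le2\,\mathrm{TV}(p,p').\tag9$$

**Proof of Theorem 3.** As before, let $p_X$ be the law of $A((UX)_{[n]})$ for fixed $X$ and Haar $U$. Put
$$\varphi=\frac1{10},\qquad\lambda=\frac{\varepsilon}{10\log(1/(\delta\beta))},\qquad T=\Big\lceil\frac{C}{\varepsilon^2}\log^5\frac{nR}{\varepsilon\delta\beta}\Big\rceil,\qquad N=n+2RT.$$
The algorithm is as follows.

1. Draw $(E_z)$ and a uniform $i\in[R]$. Let $X$ be the first $m=n+2iT$ records.
2. On datasets $Y$ with $m-2T$ rows, define $a_z(Y)=1\{\chi(p_Y)=z\}$. Form $\ell_z(X)$ by (8), with $(m-2T,m)$ in place of $(n,N)$.
3. Put $g(X)=\sup_z(\ell_z(X)-\log0.6)_+/(2\lambda)$. Let $\hat z(X)$ be the $z$ with $\ell_z(X)>\log0.6$, or $z_0$ if there is none.
4. Output $\hat z(X)$ if $g(X)+\mathrm{Lap}(1/\varepsilon)>1+\varepsilon^{-1}\log(1/\delta)$. Otherwise output $z_0$.

Our choice of $T$ makes Proposition 9 applicable with error $\beta/20$.

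*The choice in step 3 is unique.* Let $S,S'$ attain $\ell_z(X),\ell_{z'}(X)$ for $z\ne z'$. Use $B=S\cap S'$ in both minima. Since $|S\setminus B|\le m-|S'|$ and $|S'\setminus B|\le m-|S|$,
$$\ell_z(X)+\ell_{z'}(X)\le s_z(X_B)+s_{z'}(X_B)\le2\log0.6 .$$
The last inequality uses $\bar a_z+\bar a_{z'}\le1$.

*Privacy.* Fix the random choices of step 1 and neighbours $X,X'$. By Proposition 9, $g$ has sensitivity one. If $\max(g(X),g(X'))>1$, then $\hat z(X)=\hat z(X')$, and the Laplace mechanism gives the required inequality. Otherwise both runs output $z_0$ except with probability at most $\delta/2$.

*Accuracy.* For $j\ge n$, let $I_j=\mathbb E\,\mathrm{KL}(p_X\|A(P^n))$ with $X\sim P^j$. By convexity and (7), $I_n\le I_P(A)$, which we may assume finite.

Let $X\sim P^m$ and $Y=(UX)_{[m-2T]}$. Then $Y\sim P^{m-2T}$ and $\mathbb E_Up_Y=p_X$. Hence
$$\mathbb E\,\mathrm{KL}(p_Y\|p_X)=I_{m-2T}-I_m .$$
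These differences telescope, so their average over $i$ is at most $I_P(A)/R$.

The variable $z^*=\chi(p_X)$ has law $A(P^n)$. By (9) and Pinsker's inequality,
$$\mathbb E[1-\bar a_{z^*}(X)]\le\sqrt{2I_P(A)/R}.$$
So $\bar a_{z^*}(X)\ge0.9$, and hence $s_{z^*}(X)\ge0$, except with probability $15\sqrt{I_P(A)/R}$.

The variable $z^*$ is unchanged when $X$ is rotated by $\mathcal U_m$. We may therefore apply Proposition 9(2) to $a_{z^*}$. By Markov's inequality, $\ell_{z^*}(X)\ge s_{z^*}(X)-0.1$ except with probability $\beta/2$.

When both events hold, $\hat z(X)=z^*$ and
$$g(X)\ge0.2/\lambda\ge1+\varepsilon^{-1}\log(1/(\delta\beta)).$$
Step 4 then outputs $z^*$ except with probability $\beta/2$. ∎

**Proof of Corollary 4.** For the second inequality, take an $A$ that nearly attains $\Phi(r)$. Apply Theorem 3 with error $\beta/2$ and
$$R=\lceil900(1+I(X;A(X)\mid\theta))/\beta^2\rceil.$$
Average over $\theta$ using concavity of the square root.

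For the first inequality, it suffices to show that an $(\varepsilon,\delta)$-DP algorithm $M$ on $N$ samples has $I(X;M(X)\mid\theta)\le C\varepsilon^2N$. Bounds of this kind are standard, and we include a proof. The rows are independent given $\theta$, so
$$I(X;M(X)\mid\theta)\le\sum_iI(X_i;M(X)\mid X_{-i},\theta).\tag{10}$$

Let $p$ be the output law on a dataset, and let $p_0$ be the law when row $i$ is replaced by zero. Put $q=(1-\delta)p_0+\delta\,\mathrm{Unif}(\mathcal Z)$. As $q$ does not depend on row $i$, the $i$th term of (10) is at most the supremum over datasets of
$$\mathrm{KL}(p\|q)=\sum_z\big(p\log(p/q)-p+q\big).$$

On the set $\{p>12q\}$ we have $p\ge2e^\varepsilon p_0$. By privacy, this set has $p$-mass at most $2\delta$. It therefore contributes at most $2\delta\log(|\mathcal Z|/\delta)$.

The other terms contribute at most
$$C\sum_z(\sqrt p-\sqrt q)^2\le C\delta+C\sum_z(\sqrt p-\sqrt{p_0})^2.$$
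For $x\ge y\ge0$, we have $(\sqrt x-\sqrt y)^2\le2(x-e^\varepsilon y)_++2\varepsilon^2y$. So privacy bounds the last sum by $C(\delta+\varepsilon^2)$. The assumption on $\delta$ now gives $\mathrm{KL}(p\|q)\le C\varepsilon^2$. ∎

## 7. What cannot be improved

Some distributional assumption is necessary. Distinguishing $\mathrm{Ber}(0)$ from $\mathrm{Ber}(3/n)$ takes $n$ samples and one output bit. By group privacy, it takes $\Omega(n/\varepsilon)$ samples privately.

For both propositions below, let $\theta\sim\mathcal N(0,I_d)$ and $X_i\sim\mathcal N(\theta,I_d)$. With $N$ samples, the posterior mean is $\hat\theta=\sum_iX_i/(N+1)$ and its risk is $d/(N+1)$.

### 7.1 Sample size

**Proposition 10.** *If $N\ge d/\varepsilon^2$, then every $\varepsilon$-DP estimator satisfies*
$$\mathbb E\|M(X)-\theta\|^2\ge\frac d{N+1}+\frac{cd^2}{\varepsilon^2N^2}.$$

*Proof.* The excess risk equals $\mathbb E\|M(X)-\hat\theta\|^2$. Let $j=\lfloor d/\varepsilon^2\rfloor$, and condition on $\theta$ and on all but the first $j$ rows. Then $\hat\theta$ is Gaussian with covariance $vI_d$, where $v=j/(N+1)^2$.

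Neighbouring output laws of an $\varepsilon$-DP algorithm have KL divergence at most $\varepsilon^2/2$ [BS]. As in (10), the conditional mutual information between $\hat\theta$ and $M(X)$ is at most $j\varepsilon^2/2\le d/2$. By the Gaussian rate-distortion bound, information $J$ forces squared error at least $dv\,e^{-2J/d}$. The excess risk is thus at least $dv/e$. ∎

Now let $n\ge d/\varepsilon^2$ be large. Let $A$ project the $n$-sample posterior mean onto the ball of radius $n$ and round it to a grid of mesh $n^{-3}$. Then $k=O(d\log n)$, and $A$ has risk $d/(n+1)+O(n^{-3})$. Any simulation of $A$ with $\beta=n^{-5}$ obeys the same risk bound. We may assume $n\le N\le2n$, and Proposition 10 then forces
$$N-n\ge\frac{cd}{\varepsilon^2}\ge\frac{ck}{\varepsilon^2\log n}.$$

So the first bound in (1) is optimal up to logarithmic factors in the range $k\lesssim\varepsilon^2n$. In the remaining range, the terms of the second bound match known lower bounds.

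* Estimating a mean in the unit ball to error $\alpha$ has $n\asymp d/\alpha^2$ and $k=\tilde O(d)$. It requires $\tilde\Omega(d/(\alpha\varepsilon))=\tilde\Omega(\sqrt{nk}/\varepsilon)$ samples privately [KLSU].
* Selecting among $e^k$ well-separated means requires $\Omega(k/\varepsilon)$ samples, by the standard packing argument.

### 7.2 Running time

Let $d\to\infty$, $N\ge d/\varepsilon$ and $\alpha\to0$. Put $\gamma=d/(4\varepsilon N)$ and $s=16\alpha/\gamma$. Following [CDMM], consider distinguishing $N$ samples from $\mathcal N(0,I)$ from $N$ samples from
$$(1-\gamma)\,\mathcal N(-\gamma sv,I)+\gamma\,\mathcal N((1-\gamma)sv,I),$$
where $v$ is a hidden uniform unit vector. They show that the degree-$D$ advantage is $O(1)$ when $N\gamma^2\ge1$ and $N\le d\gamma^2/(\alpha^4\mathrm{poly}(D))$. For our $\gamma$, these conditions read
$$N\le\frac{d^2}{16\varepsilon^2},\qquad\alpha\le\frac{d^{3/4}}{\varepsilon^{1/2}N^{3/4}\,\mathrm{poly}(D)}.\tag{11}$$

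**Proposition 11.** *Suppose an $\varepsilon$-DP algorithm $M$ is within $\alpha$ of the empirical mean with probability at least $p$ in the Bayesian model above. Then one call to $M$ gives a test that accepts the null distribution with probability at least $p$, and the mixture with probability $o(1)$.*

*Proof.* Draw $\theta\sim\mathcal N(0,I)$ and add it to every row. Accept if the output of $M$ is within $\alpha$ of the resulting empirical mean. The claim for the null distribution is immediate.

Under the mixture, given $v$, the law of $\theta-\gamma sv$ is within $O(\alpha)$ of $\mathcal N(0,I)$ in total variation. Up to an error $o(1)$, the rows are therefore $X_i'=X_i+b_isv$. Here $X$, $v$ and the variables $b_i\sim\mathrm{Ber}(\gamma)$ are independent.

With probability $1-o(1)$, we have $\sum_ib_i\in[\gamma N/2,2\gamma N]$. Fix such a $b$, and fix $X$. The empirical means satisfy $\bar X'=\bar X+rv$ with $r\ge8\alpha$. By group privacy, the acceptance probability is at most
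$$e^{2\varepsilon\gamma N}\Pr\big[\|M(X)-\bar X-rv\|\le\alpha\big]\le e^{d/2}\sup_y\Pr[\|v-y\|\le1/8]\le e^{d/2}4^{1-d}=o(1).$$
The first inequality holds because $v$ is independent of $M(X)$. ∎

In the range (11), this gives the computational lower bound of [CDMM] at constant failure probability.

Finally, take $\varepsilon=1$ and $n=\lceil d^{3/2}\rceil$, and apply Theorem 1 to the efficient algorithm $A$ of Section 7.1. The resulting excess risk is $\tilde O(d^2/N^2)$. After rescaling by $(N+1)/N$, the estimator satisfies Proposition 11 with $p=1-o(1)$ and $\alpha=\tilde O(d^{-1/2})$. This is polynomially smaller than the threshold $d^{-3/8}$ in (11). A polynomial-time version of Theorem 1 would therefore solve a problem that is hard for polynomials of degree $d^{c}$.

## References

* [AGHSV] B. Axelrod, S. Garg, Y. Han, V. Sharan, G. Valiant. On the statistical complexity of sample amplification. *Ann. Statist.*, 2024.
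* [AUZ] H. Asi, J. Ullman, L. Zakynthinou. From robustness to privacy and back. ICML 2023.
* [BBG] B. Balle, G. Barthe, M. Gaboardi. Privacy amplification by subsampling: tight analyses via couplings and divergences. NeurIPS 2018.
* [BGH+] M. Bun, M. Gaboardi, M. Hopkins, R. Impagliazzo, R. Lei, T. Pitassi, S. Sivakumar, J. Sorrell. Stability is stable. arXiv:2303.12921.
* [BLMS] G. Brown, E. Linder, M. Majid, V. Singhal. Privately estimating monotone statistics in polynomial time. arXiv:2605.27912.
* [BMNSY] R. Bassily, S. Moran, I. Nachum, J. Shafer, A. Yehudayoff. Learners that use little information. arXiv:1710.05233.
* [BS] M. Bun, T. Steinke. Concentrated differential privacy: simplifications, extensions, and lower bounds. TCC 2016.
* [CD] R. Cummings, D. Durfee. Individual sensitivity preprocessing for data privacy. SODA 2020.
* [CDMM] S. Chen, J. Ding, M. Majid, W. McKelvie. Computation-utility-privacy tradeoffs in Bayesian estimation. arXiv:2603.18254.
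* [CDP] W.-K. Chen, N. Dafnis, G. Paouris. Improved Hölder and reverse Hölder inequalities for Gaussian random vectors. *Adv. Math.* 280, 2015.
* [DL] C. Dwork, J. Lei. Differential privacy and robust statistics. STOC 2009.
* [Fit] J. Fitzsimons. Pure-DP statistical query release at the conjectured square-root rate. arXiv:2607.20418.
* [FR] P. Frankl, V. Rödl. Forbidden intersections. *Trans. Amer. Math. Soc.* 300, 1987.
* [GKM] B. Ghazi, R. Kumar, P. Manurangsi. User-level differentially private learning via correlated sampling. NeurIPS 2021.
* [GL] V. Guruswami, S. Li. Density Frankl–Rödl on the sphere. arXiv:2505.09839.
* [HKMN] S. Hopkins, G. Kamath, M. Majid, S. Narayanan. Robustness implies privacy in statistical estimation. STOC 2023.
* [KLSU] G. Kamath, J. Li, V. Singhal, J. Ullman. Privately learning high-dimensional distributions. COLT 2019.
* [KR] B. Klartag, O. Regev. Quantum one-way communication can be exponentially stronger than classical communication. STOC 2011.
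* [LRSS] E. Linder, S. Raskhodnikova, A. Smith, T. Steinke. Privately evaluating untrusted black-box functions. STOC 2025.
* [NRS] K. Nissim, S. Raskhodnikova, A. Smith. Smooth sensitivity and sampling in private data analysis. STOC 2007.
* [Ver] R. Vershynin. Introduction to the non-asymptotic analysis of random matrices. arXiv:1011.3027.
* [ZYE] R. Zare Moayedi, M. H. Yassaee, J. B. Ebrahimi. Optimal private Gaussian multi-sampling. arXiv:2611.30146.
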